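\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Zs}{Z_{\mathrm{sph}}}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{A Computational Phase Transition for Gaussian Spin Glasses}
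\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Sherrington--Kirkpatrick critical point $\beta=1$ is a computational threshold for spin glasses with independent centered Gaussian couplings and an arbitrary variance profile. Suppose that every local field has variance at most $\beta^2$ and that the $3$-spin terms are sufficiently weak. If $\beta<1$, simulated annealing samples in polynomial time. If $\beta>1$, no polynomial-time algorithm samples from all such models, even with total variation error $1-1/\mathrm{poly}(N)$, unless learning parity with noise is easy.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

We consider sampling from Ising spin glasses whose interaction structure is arbitrary and whose couplings are independent centered Gaussians. A \emph{profile} $s$ on $N$ spins is a list of nonempty sets $e\subseteq[N]$, called \emph{terms}, with variances $s_e\ge0$. Its \emph{arity} is the largest size of a term. For independent standard Gaussians $g=(g_e)$, the Gibbs measure on $\{\pm1\}^N$ is
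\begin{equation}\label{eq:model}
\mu_{s,g}(x)\propto e^{H(x)},\qquad H(x)=\sum_e\sqrt{s_e}\,g_e\,\chi_e(x),\qquad \chi_e(x)=\prod_{i\in e}x_i .
\end{equation}
The profile is fixed before the disorder $g$ is drawn. We measure the inverse temperature and the strength of the higher-order terms by
\[
\beta(s)^2=\max_i\sum_{e\ni i}s_e,\qquad \delta(s)=\max_i\sum_{e\ni i,\ |e|\ge3}s_e .
\]
The Sherrington--Kirkpatrick (SK) model has $s_e=\beta^2/N$ on all pairs, so $\beta(s)\to\beta$ and $\delta(s)=0$. Multi-species, Edwards--Anderson and mixed $p$-spin models are also of the form \eqref{eq:model}.

For worst-case spin systems, the theorems of Weitz \cite{Wei06} and Sly \cite{Sly10} show that a physical phase transition can be the exact boundary of efficient sampling. It is natural to ask for the same statement for spin glasses. On the algorithmic side, Du, Huang, Mohanty and Rajaraman \cite{DHMR26} recently showed that simulated annealing samples from the SK model for all $\beta<1$, and they raised the question of the true algorithmic threshold for sampling from spin glasses. The evidence for hardness at $\beta>1$ concerns particular Markov chains or stable algorithms \cite{EMS22,Sel25}. Such evidence can mislead: in some sparse spin glasses, linear algebra samples where all stable algorithms fail \cite{ZSSJ26}. The usual reductions do not apply, because they encode an instance in the couplings, and here the couplings are pure noise.

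Our main result locates the threshold for all polynomial-time algorithms, under the standard assumption that learning parity with noise (LPN) is hard; see Assumption~\ref{as:lpn}. Below, $\widehat\mu$ is the law of the output of an algorithm given $(s,g)$.

\begin{theorem}\label{th:main}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\beta<1$ and $p\ge3$. There are $\delta,C>0$ such that, for every $\eps\in(0,1)$ and every profile of arity at most $p$ with $\beta(s)\le\beta$ and $\delta(s)\le\delta$, simulated annealing with $(2N/\eps)^C$ steps achieves $\E\,\dtv(\widehat\mu,\mu_{s,g})\le\eps$.
\item[(b)] Let $\beta>1$ and $\delta,a>0$. Under the LPN assumption, no polynomial-time algorithm achieves
\[
\E\,\dtv(\widehat\mu,\mu_{s,g})\le1-N^{-a}
\]
for all large $N$ and all profiles of arity at most $3$ with $\beta(s)\le\beta$ and $\delta(s)\le\delta$.
\end{enumerate}
\end{theorem}

Part (b) is the main contribution. To our knowledge, it is the first hardness result at the spin glass critical point that uses a standard assumption and unmodified random couplings. Part (a) shows that its threshold is sharp. As in Sly's theorem, hardness is a statement about a class of models. The hard profiles are inhomogeneous, and we do not prove hardness for the SK model itself.

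We prove (b) by an average-case reduction between temperatures: a Gaussian spin glass at any temperature can be simulated by one that is barely supercritical.

\begin{theorem}\label{th:reduction}
Let $s$ be a profile of arity at most $3$ with $n$ spins and $m\ge1$ terms. Let $\eps\in(0,1)$ and $K=n+m+\sum_es_e+1/\eps$. Given $(s,g,\eps)$, a randomized algorithm running in time $\mathrm{poly}(K)$ outputs a profile $s'$ on $N$ spins, disorder $g'$, and a $\mathrm{poly}(K)$-time map $\dec:\{\pm1\}^N\to\{\pm1\}^n$ with the following properties.
\begin{enumerate}
\item[(i)] The profile $s'$ depends only on $(s,\eps)$, with $\beta(s')\le1+\eps$ and $\delta(s')\le\eps$. Its arity is the larger of $2$ and the arity of $s$.
\item[(ii)] If $g$ is a standard Gaussian vector, then so is $g'$, and $\E\,\dtv(\dec_\#\mu_{s',g'},\,\mu_{s,g})\le\eps$.
\end{enumerate}
\end{theorem}

The $3$-spin terms are needed only to encode LPN. For purely pairwise models, the reduction has the following unconditional consequence.

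\begin{corollary}\label{cor:ground}
Suppose that for some $\beta>1$, a polynomial-time algorithm achieves $\E\,\dtv(\widehat\mu,\mu_{s,g})\le1/2$ on all profiles of arity $2$ with $\beta(s)\le\beta$. Then on every graph with i.i.d.\ centered Gaussian couplings, an exact ground state can be found in polynomial time with probability $1/2-o(1)$. This includes the SK model and the Edwards--Anderson model in every dimension.
\end{corollary}

\subsection{Technical overview}

\parhead{Hardness at low temperature.} Take many random parities with Gaussian couplings, and tune the temperature to the condensation point. With inverse polynomial probability, a Gibbs sample then has as much energy as a planted solution would have. A change of measure shows that an algorithm which finds such configurations in pure noise also finds planted ones, and this breaks LPN. Long parities can be split into $3$-spin terms, at the price of making $\beta(s)$ polynomially large.

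\parhead{Raising the temperature.} We replace each spin by an SK model on $M$ sites at inverse temperature $1+M^{-3/10}$. The exponent is chosen between $1/4$ and $1/3$. Since it is below $1/3$, the spherical version of the block condenses on the top eigenvector $\pm v$ of its interaction matrix. Since it is above $1/4$, a second moment computation shows that the Ising block does the same. The block therefore stores one bit, namely $\sign\langle v,x\rangle$.

We join the blocks by weak Gaussian tensors. Each original coupling is hidden in the component of a tensor along the product of the top eigenvectors, and all other components are fresh noise. Two samples from a block have very small overlap orthogonally to $v$, so this noise averages out. The overlap along $v$ is about $M^{-3/10}$ in absolute value. Thus a $3$-spin coupling of unit strength costs total variance about $M^{9/10}$, which is negligible per site.

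\parhead{The algorithm.} Annealing succeeds once each monomial $\chi_e$ relaxes at a polynomial rate under Glauber dynamics. To prove this, we use the fact that flipping $x_i$ has the same effect as negating the couplings at $i$. Suppose a slowly varying function is correlated with $x_i$. We write it as a stochastic integral over these couplings. The integrands are again slowly varying, and they are correlated with the neighbors of $i$ in the model where $x_i$ is pinned. This gives a recursion that contracts by $\beta^2+O(\delta)$ and loses a constant factor in the time scale.

\subsection{Related work}

\parhead{Sampling from spin glasses.} Polynomial-time samplers for the SK model at all $\beta<1$ appear in \cite{LSS26,DHMR26,HLY26}. A spectral gap has been claimed by OpenAI; see the account in \cite{DHMR26}. On the SK model, \cite{DHMR26} has a much better running time than Theorem~\ref{th:main}(a). Sparse random graphs are treated in \cite{LMRW24,EZ26}. At low temperature, disorder chaos rules out stable samplers \cite{EMS22}, and Glauber dynamics mixes exponentially slowly for large $\beta$ \cite{Sel25}.

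\parhead{Computational phase transitions.} Ising models with worst-case couplings are tractable below spectral width $1$ \cite{EKZ22}. Hardness above this width was shown by Kunisky \cite{Kun24} under a statistical conjecture, and by Galanis, Kalavasis and Kandiros \cite{GKK24} under $\mathsf{NP}\ne\mathsf{RP}$; see also \cite{GSV26,RV26}. In all of these works, the couplings are designed by the reduction. For unplanted Gaussian disorder, Vafa and Vaikuntanathan \cite{VV25} deduce hardness of the symmetric perceptron and of number partitioning from lattice problems.

\parhead{Our techniques.} Using the two phases of a slightly supercritical gadget as a bit is the idea of \cite{Sly10,GKK24}. We analyze our gadget by comparing the SK and spherical models conditionally on the spectrum. This comparison goes back to Comets \cite{Com96}, and its second moment form near criticality is due to Du and Huang \cite{DH26}; see also \cite{CLSX26}. Condensation in the spherical model is studied in \cite{KTJ76,LS19}. The link between spin glasses and decoding is due to Sourlas \cite{Sou89}.

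Our analysis of annealing follows \cite{HMRW24} in avoiding worst-case starts. Like \cite{GSZ26}, it only tracks the energy. The recursion over pinned models is in the spirit of \cite{Wei06}, and its main step dualizes the martingale proof of the Gaussian log-Sobolev inequality \cite{CHL97}.

\parhead{Organization.} Section~\ref{sec:prelim} fixes notation and reduces Theorem~\ref{th:main}(a) to a relaxation estimate. Section~\ref{sec:warmup} deduces Theorem~\ref{th:main}(b) from Theorem~\ref{th:reduction}. Section~\ref{sec:reduction} proves the latter using a description of one block, which is established in Section~\ref{sec:block}. Section~\ref{sec:relax} proves the relaxation estimate. Three auxiliary lemmas are proved in Appendix~\ref{app}.

\subsection{Future directions}

\parhead{Pairwise hardness.} By Theorem~\ref{th:reduction}, it suffices to solve the following problem with polynomially large variances.

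\begin{problem}
Prove Theorem~\ref{th:main}(b) for arity $2$, under a standard assumption.
\end{problem}

\parhead{Stronger higher-order terms.} Our recursion is wasteful on terms of size at least $3$.

\begin{problem}
Does Theorem~\ref{th:main}(a) hold with no condition on $\delta(s)$?
\end{problem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\begin{itemize}
\item The letters $C,c$ denote positive constants that may change between lines. They are absolute in Sections~\ref{sec:reduction} and~\ref{sec:block}, and elsewhere may depend on the fixed parameters.
\item We write $\langle f\rangle_\mu$ or $\langle f\rangle$ for a Gibbs average, and $\E$ for an average over the disorder.
\item A set may occur several times in a profile. Merging its copies adds their variances, and does not change the law of the Gibbs measure.
\item Algorithms are described with real numbers. The only operations needed are elementary functions, Gaussian sampling and computing a top eigenvector. Carrying these out to polynomially many bits changes all probabilities below by exponentially small amounts.
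\end{itemize}

\subsection{Simulated annealing}

A step of Glauber dynamics for $\mu$ resamples a uniformly random spin from its conditional law. Its transition operator is $P=I+\calL/N$, with spectrum in $[0,1]$, and its Dirichlet form is
\[
\calE_\mu(f)=-\langle f\,\calL f\rangle_\mu=\sum_{x\sim x'}c_\mu(x,x')\bigl(f(x)-f(x')\bigr)^2,
\qquad c_\mu(x,x')=\frac{\mu(x)\mu(x')}{\mu(x)+\mu(x')} .
\]
The sum is over the edges of the hypercube. Given integers $J$ and $T$, \emph{simulated annealing} starts from the uniform measure and, for $j=1,\dots,J$, takes $NT$ Glauber steps for $\mu_j\propto e^{jH/J}$.

We measure the part of an observable $\varphi$ that has not relaxed by time $T>0$ by
\begin{equation}\label{eq:Phi}
\Phi_T(\mu,\varphi)=\max_f\Bigl\{2\Cov_\mu(\varphi,f)-\langle f^2\rangle_\mu-T\,\calE_\mu(f)\Bigr\}.
\end{equation}
With $\bar\varphi=\varphi-\langle\varphi\rangle$, the maximizer is $f=(I-T\calL)^{-1}\bar\varphi$ and the maximum is $\langle\bar\varphi f\rangle$. The resolvent is a Markov operator. So if $|\varphi|\le1$, then $|f|\le2$ and $0\le\Phi_T\le1$.

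\begin{theorem}\label{th:relax}
Let $\beta<1$ and $p\ge3$. There are $\delta,c,C>0$ such that, for every profile of arity at most $p$ with $\beta(s)\le\beta$ and $\delta(s)\le\delta$, every set $S$ of at most $p$ spins and every $T\ge1$,
\[
\E\,\Phi_T(\mu_{s,g},\chi_S)\le CT^{-c}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
After merging, there are at most $N^p$ terms. Let $h=\sum_e\sqrt{s_e}|g_e|$, so that $|H|\le h$ and $\E h^2\le N^{2p}$. The second derivative of the Gibbs measure in the inverse temperature has $\ell^1$ norm at most $2h^2$. By Taylor's theorem,
\[
\bigl\|\mu_{j-1}-\mu_j+J^{-1}(H-\langle H\rangle_{\mu_j})\mu_j\bigr\|_{\ell^1}\le h^2/J^2 .
\]
Let $P_j$ be the transition operator for $\mu_j$. Since $(1-\lambda/N)^{2NT}\le(1+T\lambda)^{-1}$ for $\lambda\in[0,N]$, we have $\langle(P_j^{NT}\bar\varphi)^2\rangle_{\mu_j}\le\Phi_T(\mu_j,\varphi)$. Markov kernels contract total variation and $P_j$ is reversible, so
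\[
\dtv(\widehat\mu,\mu_J)\le\sum_{j=1}^J\dtv(\mu_{j-1}P_j^{NT},\mu_j)
\le\frac{h^2}J+\frac1J\sum_{j=1}^J\sum_e\sqrt{s_e}\,|g_e|\,\Phi_T(\mu_j,\chi_e)^{1/2}.
\]
Theorem~\ref{th:relax} applies to each $\mu_j$. By Cauchy--Schwarz, the right side has expectation at most $N^{2p}/J+CN^pT^{-c/2}$. Taking $J$ and $T$ polynomial in $N/\eps$ completes the proof.
\end{proof}

\subsection{Learning parity with noise}

Let the secret $z^*\in\{\pm1\}^k$ be uniform. An \emph{LPN sample} with noise rate $\eta$ is a pair $(A,b)$, where $A\subseteq[k]$ is uniform and $b$ equals $\chi_A(z^*)$ with its sign flipped with probability $\eta$. The usual assumption \cite{BFKL93} allows any polynomial number of samples. We need only the following.

\begin{assumption}[LPN]\label{as:lpn}
There is $\eta\in(0,1/2)$ such that no polynomial-time algorithm, given $k^2$ independent samples, recovers $z^*$ with probability at least $k^{-O(1)}$ for all large $k$.
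\end{assumption}

Our reduction is classical and calls the sampler once. So if the assumption holds for quantum algorithms, then so does Theorem~\ref{th:main}(b).

\section{Warmup: Hardness at low temperature}\label{sec:warmup}

Set $m=k^2$ and $t^2=(2\log2)/k$. Consider data $(A_j,g_j)_{j\le m}$, where the sets $A_j\subseteq[k]$ are independent and uniform. Under the \emph{null} law $\mathbb Q$, the $g_j$ are independent standard Gaussians. Under the \emph{planted} law $\mathbb P$, we draw a uniform $z^*$ and add $t\chi_{A_j}(z^*)$ to each $g_j$. Define
\[
\ell(z)=2^{-k}\exp\Bigl(t\sum_jg_j\chi_{A_j}(z)-\frac{mt^2}2\Bigr),\qquad L=\sum_z\ell(z),\qquad \pi(z)=\frac{\ell(z)}L .
\]
For every nonnegative function $F$ of a configuration and the data,
\begin{equation}\label{eq:change}
\E_{\mathbb P}F(z^*)=\E_{\mathbb Q}\sum_z\ell(z)F(z).
\end{equation}
Call $z$ \emph{heavy} if $\ell(z)\ge1$.

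\begin{lemma}[Heavy configurations are hard to find]\label{lem:hard}
Under the LPN assumption, no polynomial-time algorithm, given data from $\mathbb Q$, outputs a heavy configuration with probability at least $k^{-O(1)}$ for all large $k$.
\end{lemma}

\begin{proof}
Let $\hat z$ be the output. By \eqref{eq:change}, $\mathbb P(\hat z=z^*)=\E_{\mathbb Q}\,\ell(\hat z)\ge\mathbb Q(\hat z\text{ is heavy})$. It remains to generate planted data from LPN samples $(A_j,b_j)$.

Under $\mathbb P$, given $z^*$ and $A_j$, the magnitude $|g_j|$ has the law of $|\mathcal N(t,1)|$. Given this magnitude, $\sign(g_j)\chi_{A_j}(z^*)$ has mean $\tanh(t|g_j|)$. So we draw $|g_j|$, and let $\sign(g_j)$ be $b_j$ times an independent sign of mean $\tanh(t|g_j|)/(1-2\eta)$. This is exact unless one of these ratios exceeds $1$, which has probability at most $2me^{-ck}$.
\end{proof}

\begin{lemma}[Gibbs samples are sometimes heavy]\label{lem:heavy}
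For large $k$, we have $\E_{\mathbb Q}\,\pi(z\text{ is heavy})\ge ck^{-3/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:change}, the left side equals $\E_{\mathbb P}[\one\{\ell(z^*)\ge1\}/L]$. Since $mt^2=2k\log2$, the variable $\log\ell(z^*)$ has law $\mathcal N(0,2k\log2)$ under $\mathbb P$. It therefore lies in $[0,1]$ with probability at least $c/\sqrt k$. For $z\ne z^*$, the products $\chi_{A_j}(z)\chi_{A_j}(z^*)$ are independent uniform signs, so
\[
\E_{\mathbb P}\sum_{z\ne z^*}\ell(z)\le(\cosh t^2)^m\le e^{mt^4/2}\le3 .
\]
By Markov's inequality, with probability at least $c/\sqrt k-3/k$ we have both $\ell(z^*)\ge1$ and $L\le k+3$.
\end{proof}

\begin{lemma}[Reducing the arity]\label{lem:arity}
From data drawn from $\mathbb Q$, one can construct in polynomial time a model \eqref{eq:model} of arity at most $3$ on spins $(z,y)$ with the following properties. Its profile depends only on $(A_j)$ and has total variance $\mathrm{poly}(k)$. Its disorder is standard Gaussian given $(A_j)$. Its $z$-marginal is within expected total variation distance $O(k^{-5})$ of $\pi$.
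\end{lemma}

\begin{proof}
For each $j$, introduce spins $y_{j,1},\dots,y_{j,k}$ and set $y_{j,0}=1$. For $l\le k$, include the monomial $y_{j,l-1}y_{j,l}z_l$ if $l\in A_j$, and $y_{j,l-1}y_{j,l}$ otherwise. Give it the coupling $k^{10}g_{j,l}$, where $g_{j,l}$ is a fresh standard Gaussian. Finally, include the monomial $y_{j,k}$ with coupling $tg_j\prod_l\sign(g_{j,l})$. All these couplings are independent centered Gaussians.

Write $e^{J\chi}=\cosh J\,(1+\chi\tanh J)$ and sum over $y_{j,1},\dots,y_{j,k}$. Only the empty product and the product of all $k+1$ monomials survive. So the $z$-marginal is proportional to
\[
\prod_j\Bigl(1+\chi_{A_j}(z)\tanh(tg_j)\prod_l\tanh\bigl(k^{10}|g_{j,l}|\bigr)\Bigr).
\]
With probability $1-O(k^{-5})$, all $|g_{j,l}|\ge k^{-8}$ and all $t|g_j|\le1$. Deleting the inner product then changes each factor by a relative error $O(ke^{-k^2})$, and yields $\pi$.
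\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(b), given Theorem~\ref{th:reduction}]
Apply Lemma~\ref{lem:arity} to data from $\mathbb Q$, and then apply Theorem~\ref{th:reduction} with $\eps=k^{-3}$. For large $k$, the resulting profile has $\beta(s')\le\beta$ and $\delta(s')\le\delta$. By Lemma~\ref{lem:heavy}, a Gibbs sample decodes to a heavy $z$ with probability at least $k^{-2}$.

Take the disjoint union of $k^3$ independent copies of this construction. It has $N=\mathrm{poly}(k)$ spins and satisfies the same two bounds, and its disorder is standard Gaussian given its profile. For an exact Gibbs sample, with probability at least $1-e^{-k}$ some copy decodes to a configuration that is heavy for its own data. For a sampler with expected error at most $1-N^{-a}$, this happens with probability at least $N^{-a}-e^{-k}$.

Now, given one data set from $\mathbb Q$, place it in a uniformly random copy and generate the other copies ourselves. Run the sampler and decode the chosen copy. The result is heavy with probability at least $(N^{-a}-e^{-k})/k^3$, contradicting Lemma~\ref{lem:hard}.
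\end{proof}

\section{Reducing low temperature to near-critical temperature}\label{sec:reduction}

Let $M$ be a large odd integer, and set
\[
\tau=M^{-3/10},\qquad \beta_M=1+\tau,\qquad q=1-1/\beta_M\in[\tau/2,\tau].
\]
Let $W\sim\mathrm{GOE}(M)$, with variance $1/M$ off the diagonal and $2/M$ on it. Let $v$ be a unit top eigenvector of $W$, with a uniformly random sign. A \emph{block} is the SK measure $\mu_W(x)\propto\exp(\frac{\beta_M}2\langle x,Wx\rangle)$ on $\{\pm1\}^M$. We identify $x$ with the unit vector $y=x/\sqrt M$. For unit vectors $y,y'$, write
\[
u=\langle v,y\rangle,\qquad u'=\langle v,y'\rangle,\qquad R=\langle y,y'\rangle,\qquad r=R-uu',\qquad \Delta=|r/q|+|r/q|^3 .
\]

\begin{lemma}[A block stores one bit]\label{lem:block}
With probability at least $1-M^{-c}$ over $W$, both of the following hold.
\begin{enumerate}
\item[(a)] $\mu_W\bigl(|u^2/q-1|>M^{-0.01}\bigr)\le\exp(-M^{0.01})$.
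\item[(b)] $\bigl\langle\exp(M^{0.005}\Delta)\bigr\rangle_{\mu_W\otimes\mu_W}\le1+M^{-0.004}$.
\end{enumerate}
\end{lemma}

We defer the proof to Section~\ref{sec:block}.

\begin{proof}[Proof of Theorem~\ref{th:reduction}]
\emph{Step 1: the construction.} Let $M$ be the least odd integer above $K^{C_*}$, for a sufficiently large absolute constant $C_*$. For each $i\in[n]$, take an independent block with matrix $W_i$, eigenvector $v_i$ and configuration $x_i=\sqrt My_i$. For each term $e$, let
\[
G_e=g_e\bigotimes_{i\in e}v_i+G_e^\perp\in(\R^M)^{\otimes e},
\]
where $G_e^\perp$ is a fresh standard Gaussian in the orthogonal complement of $\bigotimes_{i\in e}v_i$. The new Hamiltonian, on $N=nM$ spins, is
\[
\sum_i\frac{\beta_M}2\langle x_i,W_ix_i\rangle+H_{\mathrm{int}}(x),\qquad
H_{\mathrm{int}}(x)=\sum_e\sqrt{s_e}\,q^{-|e|/2}\Bigl\langle G_e,\bigotimes_{i\in e}y_i\Bigr\rangle .
\]
The decoding map is $\dec(x)_i=\sign u_i$, where $u_i=\langle v_i,y_i\rangle$.

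Given the $W_i$, the $G_e$ are independent standard Gaussian tensors, so they are independent of the $W_i$. The diagonals of the $W_i$ only add a constant. Hence the new model has the form \eqref{eq:model} with standard Gaussian disorder. The term $e$ contributes variance $s_eq^{-|e|}/M\le8s_eM^{-1/10}$ at each site of its blocks. Thus $\beta(s')^2\le\beta_M^2+8KM^{-1/10}$ and $\delta(s')\le8KM^{-1/10}$, which proves (i).

\emph{Step 2: separating the signal from the noise.} Condition on $g$ and on the pairs $(W_i,v_i)$. Assume that $\sum_eg_e^2\le K^3$ and that every block satisfies Lemma~\ref{lem:block}. This fails with probability at most $K^{-2}+nM^{-c}\le\eps/2$.

Let $\alpha_i=u_i/\sqrt q$, and let $X(x)$ be the contribution of the tensors $G_e^\perp$ to $H_{\mathrm{int}}(x)$. This is a centered Gaussian field with
\begin{equation}\label{eq:covX}
\E\,X(x)X(x')=\sum_es_e\Bigl(\prod_{i\in e}(\alpha_i\alpha_i'+r_i/q)-\prod_{i\in e}\alpha_i\alpha_i'\Bigr).
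\end{equation}
In particular, $\Var X(x)=\sum_es_eq^{-|e|}-\sum_es_e\prod_{i\in e}\alpha_i^2$. So, up to an additive constant,
\[
H_{\mathrm{int}}=F+X-\tfrac12\Var X,\qquad
F(x)=\sum_e\Bigl(\sqrt{s_e}\,g_e\prod_{i\in e}\alpha_i-\frac{s_e}2\prod_{i\in e}\alpha_i^2\Bigr).
\]
Let $\Pi$ be the product of the block measures. The new Gibbs measure is proportional to $e^{F}\,e^{X-\Var X/2}\,\Pi$, and the middle factor has mean $1$ at each point.

For $z\in\{\pm1\}^n$, let $\Omega_z$ be the set of $x$ with $\dec(x)=z$ and $|\alpha_i^2-1|\le M^{-0.01}$ for all $i$. Let $\Omega=\bigcup_z\Omega_z$. Each block is symmetric under $x_i\mapsto-x_i$, so $\Pi(\Omega_z)=2^{-n}\Pi(\Omega)$. Let $H$ be the Hamiltonian of $(s,g)$. Since $\sum_e\sqrt{s_e}|g_e|\le K^2$, we have
\begin{equation}\label{eq:F}
F=H(z)-\tfrac12\textstyle\sum_es_e+O(K^2M^{-0.01})\quad\text{on }\Omega_z .
\end{equation}
Completing the square also gives $F\le\frac12\sum_eg_e^2\le K^3$ everywhere.

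\emph{Step 3: the noise averages out.} Let $Y_z$ be the average of $e^{X-\Var X/2}$ under $\Pi(\cdot\mid\Omega_z)$. Then $\E Y_z=1$, and $\E Y_z^2$ is the average of the exponential of \eqref{eq:covX} over two independent samples from $\Pi(\cdot\mid\Omega_z)$.

On $\Omega\times\Omega$ we have $|\alpha_i\alpha_i'|\le2$. A product of one, two or three of the numbers $|r_i/q|$ is at most the sum of the corresponding $\Delta_i$. Hence \eqref{eq:covX} is at most $CK\sum_i\Delta_i\le M^{0.005}\sum_i\Delta_i$. Under $\Pi(\cdot\mid\Omega_z)$ the blocks are independent, and each is conditioned on an event of probability at least $1/3$. Applying Lemma~\ref{lem:block}(b) to the nonnegative function $\exp(M^{0.005}\Delta_i)-1$ gives
\[
\E Y_z^2\le(1+9M^{-0.004})^n,\qquad\text{and so}\qquad\E|Y_z-1|\le CKM^{-0.002}.
\]

\emph{Step 4: conclusion.} Divide the measure $e^Fe^{X-\Var X/2}\Pi$ by
\[
\mathcal Z=\Pi(\Omega)\,2^{-n}\sum_z\exp\Bigl(H(z)-\tfrac12\textstyle\sum_es_e\Bigr)\ge\tfrac12e^{-K},
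\]
where the bound follows from Jensen's inequality. By \eqref{eq:F}, the set $\Omega_z$ now has mass $\mu_{s,g}(z)\,Y_z\,(1+O(K^2M^{-0.01}))$. By Lemma~\ref{lem:block}(a), the expected mass of $\Omega^c$ is at most $2n\exp(K^3+K-M^{0.01})$. So the image of this measure under $\dec$ is within expected $\ell^1$ distance $CK^2M^{-0.002}$ of $\mu_{s,g}$. Normalizing it at most doubles the distance, and (ii) follows when $C_*$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ground}]
Scale the couplings to be standard Gaussians, on a graph with $n$ vertices. Fix an edge $e$ and condition on the other couplings. The difference between the maxima of $H$ on $\{\chi_e=1\}$ and on $\{\chi_e=-1\}$ is $2g_e$ plus a constant. By a union bound over edges, with probability $1-O(1/n)$ every configuration that is not a ground state lies at least $n^{-3}$ below the maximum. The Gibbs measure with $s_e=n^{10}$ then gives mass $1-o(1)$ to the ground states. Apply Theorem~\ref{th:reduction} to this profile with $\eps=1/n$, run the sampler, and decode.
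\end{proof}

\section{The SK model slightly below the critical temperature}\label{sec:block}

In this section we prove Lemma~\ref{lem:block}. Let $\lambda_1\ge\dots\ge\lambda_M$ be the eigenvalues of $W$, and define
\[
\sigma_j^2=\frac1{\beta_MM(\lambda_1-\lambda_j)}\quad(j\ge2),\qquad J_0=\lceil M^{0.001}\rceil .
\]
The next lemma is derived from known random matrix estimates in Appendix~\ref{app}.

\begin{lemma}\label{lem:spectrum}
With probability at least $1-M^{-c}$, we have $\|W\|\le3$ and
\[
\sum_{j=2}^{J_0}\sigma_j^2\le M^{-0.33},\qquad
\sigma_j^2\le CM^{-1/3}j^{-2/3}\ \ (j>J_0),\qquad
\Bigl|\sum_{j\ge2}\sigma_j^2-(1-q)\Bigr|\le M^{-0.33}.
\]
\end{lemma}

\subsection{The spherical model}

Let $H(y)=\frac{\beta_MM}2\langle y,Wy\rangle$. Let $\Zs$ be the uniform average of $e^H$ over the unit sphere, and let $\nu$ be the corresponding Gibbs measure.

\begin{lemma}\label{lem:sphere}
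On the event of Lemma~\ref{lem:spectrum},
\begin{align}
\nu\bigl(|u^2-q|\ge t\bigr)+\nu^{\otimes2}\bigl(|r|\ge t\bigr)&\le\exp(-cM^{0.33}t)&&\text{for }t\ge M^{-0.32},\label{eq:linear}\\
\nu^{\otimes2}\bigl(\max\{|R|,|r|\}\ge t\bigr)&\le\exp(-cMt^3)&&\text{for }t\ge4\tau.\label{eq:cubic}
\end{align}
\end{lemma}

\begin{proof}
Write $y=(u,\xi)$ in the eigenbasis, so that $u^2=1-|\xi|^2$ and $r=\langle\xi,\xi'\rangle$. Let $\gamma$ be the centered Gaussian law on $\R^{M-1}$ with independent coordinates of variances $\sigma_j^2$. Lemma~\ref{lem:spectrum} gives $\sum_j\sigma_j^4\le2M^{-0.66}$. So Bernstein's inequality gives \eqref{eq:linear} with $\gamma$ in place of $\nu$, where we read $u^2$ as $1-|\xi|^2$. In particular, $\gamma(|\xi|<1)\ge1/2$.

Under $\nu$, the vector $\xi$ has a density $\rho$ with respect to $\gamma$ that is proportional to $(1-|\xi|^2)^{-1/2}\one\{|\xi|<1\}$. The normalizing constant is at least $1/2$. Under $\gamma$, the variable $|\xi|^2$ has density at most $1/(2\sigma_2\sigma_3)\le CM$, as this already holds for the sum of its first two terms. Hence $\|\rho\|_{L^{3/2}(\gamma)}\le M^C$. By H\"older's inequality, every event $\mathcal A$ defined by $(\xi,\xi')$ satisfies
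\begin{equation}\label{eq:holder}
\nu^{\otimes2}(\mathcal A)\le M^C\gamma^{\otimes2}(\mathcal A)^{1/3}.
\end{equation}
This proves \eqref{eq:linear}, since $M^{0.33}t\ge M^{0.01}$ lets us absorb the prefactor.

For \eqref{eq:cubic}, we may assume $t\le1$. If $\max\{|R|,|r|\}\ge t$, then one of the vectors $(\xi\pm\xi')/\sqrt2$ has squared norm at most $1-t$. Each of them has law $\gamma$ under $\gamma^{\otimes2}$. Let $J=\lceil c_1Mt^3\rceil\ge J_0$. For a small enough constant $c_1$, Lemma~\ref{lem:spectrum} gives
\[
\sum_{j=2}^J\sigma_j^2\le M^{-0.33}+C(J/M)^{1/3}\le\frac t4,\qquad
\sum_{j>J}\sigma_j^2\ge1-\frac{3t}4,\qquad
\sum_{j>J}\sigma_j^4\le\frac C{Mt}.
\]
The sum $\sum_{j>J}\xi_j^2$ falls $\theta$ below its mean with probability at most $\exp(-\theta^2/(4\sum_{j>J}\sigma_j^4))$ \cite[Lemma~1]{LM00}. Taking $\theta=t/4$ yields $\gamma(|\xi|^2\le1-t)\le\exp(-cMt^3)$. Now apply \eqref{eq:holder}, noting that $Mt^3\ge M^{0.1}$.
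\end{proof}

\subsection{The proof of Lemma~\ref{lem:block}}

Let $Z$ be the uniform average of $e^H$ over the hypercube. For a small absolute constant $R_0$ chosen below, split
\[
Z^2=4^{-M}\sum_{x,x'}e^{H(y)+H(y')}=S_{\mathrm{near}}+S_{\mathrm{far}}
\]
according to whether $|R|\le R_0$ or not. Let $\E_O$ denote expectation over the Haar distributed eigenbasis, given the spectrum. Then $\E_OZ=\Zs$.

\emph{Step 1: large overlaps.} Two uniform points of the hypercube have overlap $R$ with probability $P_{\mathrm{cube}}(R)\le e^{-MI(R)}$, where $I(R)\ge R^2/2+R^4/12$ is the rate function of a fair sign. Also, $\E e^{H(y)+H(y')}=\exp(\beta_M^2M(1+R^2)/2)$. Since $\beta_M\to1$, it follows that $\E S_{\mathrm{far}}\le e^{M/2-c_0M}$ for some $c_0=c_0(R_0)>0$.

By Jensen's inequality, $\E\log\Zs\ge\E\log Z$. The latter is nondecreasing in the inverse temperature, and it equals $\beta^2M/4+o(M)$ at each fixed $\beta<1$ \cite{ALR87}. So $\E\log\Zs\ge M/4-o(M)$. Gaussian concentration then gives $\Zs^2\ge e^{M/2-c_0M/4}$ with probability $1-e^{-cM}$. By Markov's inequality, with probability $1-e^{-cM}$ the spectrum satisfies
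\begin{equation}\label{eq:far}
\E_OS_{\mathrm{far}}\le e^{-c_0M/4}\Zs^2 .
\end{equation}
From now on, fix a spectrum satisfying \eqref{eq:far} and Lemma~\ref{lem:spectrum}.

\emph{Step 2: comparing the overlap laws.} For each attainable overlap $R$ with $|R|\le R_0$, let $\mathcal I_R$ be the interval of length $2/M$ that starts at $R$ and points away from $0$. Since $M$ is odd, $|R|\ge1/M$ and these intervals have disjoint interiors. The overlap law $P_{\mathrm{sph}}$ of two uniform points on the sphere has density $(1+O(1/M))\sqrt{M/2\pi}\,(1-R^2)^{(M-3)/2}$. By Stirling's formula,
\[
P_{\mathrm{cube}}(R)\le\bigl(1+O(R^2+1/M)\bigr)\sqrt{\frac2{\pi M}}\,e^{-MR^2/2}
\le e^{C_1(MR^4+|R|)}\,P_{\mathrm{sph}}(\mathcal I_R),
\]
where $C_1$ does not depend on $R_0\le1/4$.

Put $\Gamma=e^{C_1(MR^4+|R|)}\one\{|R|\le2R_0\}$. When $|R|\le4\tau$, the exponent is $O(M^{-1/5})$. When $4\tau\le|R|\le2R_0$, it is at most $3C_1R_0M|R|^3$. So by \eqref{eq:cubic}, we can choose $R_0$ small enough that
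\begin{equation}\label{eq:Gamma}
\langle\Gamma^2\rangle_{\nu^{\otimes2}}\le1+CM^{-1/5}.
\end{equation}

\emph{Step 3: the partition function.} Let $\psi(R)=\E_Oe^{H(y)+H(y')}$ for unit vectors with overlap $R$. If $e_1,e_2$ are the normalized sum and difference of $y$ and $y'$, then
\[
H(y)+H(y')=(1+R)H(e_1)+(1-R)H(e_2).
\]
The pair $(e_1,e_2)$ is orthonormal, so $\psi$ is even and convex, and hence nondecreasing in $|R|$. By Step~2,
\[
\E_OS_{\mathrm{near}}=\sum_{|R|\le R_0}P_{\mathrm{cube}}(R)\,\psi(R)\le\int\Gamma\psi\,dP_{\mathrm{sph}}=\Zs^2\,\langle\Gamma\rangle_{\nu^{\otimes2}} .
\]
Together with \eqref{eq:far} and \eqref{eq:Gamma}, this shows that $Z/\Zs$ has variance at most $CM^{-1/5}$. Therefore $Z\ge\Zs/2$ with probability $1-CM^{-1/5}$.

\emph{Step 4: transferring the tail bounds.} Let $\mathcal A_t$ be either of the events $\{|u^2-q|\ge t\}$ and $\{|r|\ge t\}$, where $t\ge2M^{-0.32}$. In the eigenbasis, a pair of hypercube points with overlap $R$ is a uniform pair of unit vectors with overlap $R$. If $|R|\le R_0$, we can turn it into a uniform pair with any given overlap in $\mathcal I_R$ by rotating $y'$ through an angle $O(1/M)$ in the plane of $y$ and $y'$. This keeps $u$ fixed, changes $r$ by $O(1/M)$, and changes $H(y')$ by $O(1)$. By Step~2 and Cauchy--Schwarz,
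\[
\E_O\Bigl[\frac{Z^2}{\Zs^2}\,\mu_W^{\otimes2}\bigl(\mathcal A_t,\ |R|\le R_0\bigr)\Bigr]
\le C\bigl\langle\Gamma\,\one_{\mathcal A_{t/2}}\bigr\rangle_{\nu^{\otimes2}}
\le C\,\nu^{\otimes2}(\mathcal A_{t/2})^{1/2}.
\]

For (a), take $t=qM^{-0.01}$. By \eqref{eq:linear}, the right side is at most $\exp(-cM^{0.02})$. Adding \eqref{eq:far}, and using Step~3 and Markov's inequality, proves (a).

For (b), note that $M^{0.33}q\ge cM^{0.03}$ and $Mq^3\ge cM^{0.1}$. So \eqref{eq:linear} and \eqref{eq:cubic} together give
\[
\E_O\Bigl[\frac{Z^2}{\Zs^2}\,\mu_W^{\otimes2}\bigl(\Delta\ge\theta,\ |R|\le R_0\bigr)\Bigr]\le\exp(-cM^{0.03}\theta)
\qquad\text{for all }\theta\ge M^{-0.01}.
\]
On $\{|R|>R_0\}$ we use \eqref{eq:far} and the deterministic bound $M^{0.005}\Delta\le CM^{0.905}$. Integrating the tail yields
\[
\E_O\Bigl[\frac{Z^2}{\Zs^2}\,\bigl\langle e^{M^{0.005}\Delta}\,\one\{\Delta\ge M^{-0.01}\}\bigr\rangle_{\mu_W^{\otimes2}}\Bigr]\le\exp(-cM^{0.02}).
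\]
On $\{\Delta<M^{-0.01}\}$, we have $e^{M^{0.005}\Delta}\le1+2M^{-0.005}$. Step~3 and Markov's inequality now prove (b). \qed

\section{Relaxation of monomials at high temperature}\label{sec:relax}

In this section we prove Theorem~\ref{th:relax}. For a set $S$ of spins, the \emph{pinned profile} $s^S$ on $[N]\setminus S$ replaces each term $e$ by $e\setminus S$ and discards empty terms. Its Gibbs measure is $\mu_{s,g}$ conditioned on $x_S=\one$, and its disorder is still standard Gaussian. Pinning does not increase the arity, $\beta(s)$ or $\delta(s)$. Set
\[
\kappa_1=1,\qquad\kappa_k=1/36\ \ (k\ge2),\qquad D_k=2^{k-1}/\kappa_k .
\]
The value $D_1=1$ is what gives the sharp threshold.

\begin{lemma}[Recursion]\label{lem:recursion}
There is $C_0=C_0(p)>1$ such that, whenever $\beta(s)\le1$, $1\le|S|=k\le p$ and $T>0$,
\[
\E\,\Phi_T(\mu_{s,g},\chi_S)\le D_k\sum_{e\cap S\ne\emptyset}s_e\,\E\,\Phi_{T/C_0}\bigl(\mu_{s^S,g},\chi_{e\setminus S}\bigr)+\frac{C_0}T .
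\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:relax}]
Choose $\delta$ so that $\theta=\beta^2+\delta pD_p<1$. Let $d_1(T)$ and $d_*(T)$ be the suprema of $\E\,\Phi_T(\mu_{s,g},\chi_S)$ over all admissible profiles of all sizes, with $|S|=1$ and $|S|\le p$ respectively. Put $d=\beta^2d_1+\delta d_*\le1$.

In Lemma~\ref{lem:recursion}, terms $e\subseteq S$ contribute zero, and terms with $|e\setminus S|\ge2$ have $|e|\ge3$. So the sum there is at most $k\,d(T/C_0)$. This gives
\[
d_1(T)\le d(T/C_0)+C_0/T,\qquad d_*(T)\le pD_p\,d(T/C_0)+C_0/T .
\]
Hence $d(T)\le\theta\,d(T/C_0)+C_0/T$. Iterating $\lfloor\frac12\log_{C_0}T\rfloor$ times gives $d(T)\le CT^{-c}$, and $d_*\le d/\delta$.
\end{proof}

\subsection{Two ingredients}

Both lemmas below are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:scalar}
Let $(w_\sigma)$ be a probability vector on $\{\pm1\}^k$, let $\chi(\sigma)=\prod_i\sigma_i$, and let $m=\sum_\sigma w_\sigma\chi(\sigma)$. For every $f\in[-2,2]$,
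\[
2^{-k}\sum_\sigma\exp\Bigl(\kappa_kw_\sigma\bigl[2(\chi(\sigma)-m)f-f^2\bigr]\Bigr)\le1 .
\]
\end{lemma}

Let $(B_t)_{0\le t\le1}$ be a standard Brownian motion in $\R^d$. For a bounded function $V:\R^d\to\R$, let $X_t=\E[e^{V(B_1)}\mid\mathcal F_t]$. Define the \emph{integrand} $h$ of $V$ by $dX_t=X_t\,h_t\cdot dB_t$. It\^o's formula gives
\begin{equation}\label{eq:ito}
V(B_1)=\log\E e^{V(B_1)}+\int_0^1h_t\cdot dB_t-\frac12\int_0^1|h_t|^2\,dt .
\end{equation}

\begin{lemma}\label{lem:brownian}
Let $\omega:\R^d\to(0,\infty)$ be smooth with $|\nabla\log\omega|\le\Lambda$. Let $|V|,|V'|\le\Lambda$, with integrands $h,h'$. Then
\begin{align}
\E\Bigl[\omega(B_1)\int_0^1h_t\cdot dB_t\Bigr]&=\E\int_0^1h_t\cdot\nabla\omega(B_1)\,dt,\label{eq:ibp}\\
\E\Bigl[\omega(B_1)\int_0^1|h_t-h_t'|^2\,dt\Bigr]&\le C\,\E\bigl[\omega\,(V-V')^2(B_1)\bigr],\label{eq:lip}
\end{align}
where $\omega$, $V$ and $V'$ are all evaluated at $B_1$, and $C$ depends on $\Lambda$ but not on $d$.
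\end{lemma}

\subsection{The proof of Lemma~\ref{lem:recursion}}

Let $G$ be the vector of those $g_e$ with $e\cap S\ne\emptyset$. We condition on all other couplings, and prove the inequality for the conditional expectation. Write $x=(\sigma,y)$ with $\sigma=x_S$. Let
\[
\mu=\mu_{s,g},\qquad w_\sigma=\mu(x_S=\sigma),\qquad\nu(y)=\mu(\one,y)/w_{\one},\qquad m=\langle\chi_S\rangle_\mu .
\]
Let $f$ be the maximizer in \eqref{eq:Phi} for $\varphi=\chi_S$, and abbreviate $\kappa=\kappa_k$. All these objects are smooth functions of $G$. We have $\partial_{g_e}\log\mu(x)=\sqrt{s_e}(\chi_e(x)-\langle\chi_e\rangle)$, and similarly for $\nu$. So the logarithms of $\mu(x)$, $w_\sigma$, $\nu(y)$ and $c_\nu(y,y')$ are all $2\sqrt k$-Lipschitz in $G$.

\emph{Step 1: gauge symmetry.} Define
\[
U_\sigma(y)=w_\sigma\bigl[2(\chi(\sigma)-m)f(\sigma,y)-f(\sigma,y)^2\bigr],\qquad U=U_{\one},
\]
so that $|U_\sigma|\le12$. By \eqref{eq:Phi},
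\[
\Phi_T(\mu,\chi_S)+T\calE_\mu(f)=\sum_\sigma\sum_y\mu(y\mid\sigma)\,U_\sigma(y).
\]
Fix $\sigma$. The substitution $g_e\mapsto\chi_{e\cap S}(\sigma)g_e$ preserves the law of $G$. It turns $\mu(\one,y)$ into $\mu(\sigma,y)$, turns $m$ into $\chi(\sigma)m$, and turns $f(\one,y)$ into $\chi(\sigma)f(\sigma,y)$. Hence it turns $\nu$ into $\mu(\cdot\mid\sigma)$ and $U$ into $U_\sigma$. Therefore
\begin{equation}\label{eq:gauge}
\E\,\Phi_T(\mu,\chi_S)+T\,\E\,\calE_\mu(f)=2^k\,\E\langle U\rangle_\nu=D_k\cdot2\,\E\langle\kappa U\rangle_\nu .
\end{equation}

\emph{Step 2: test functions for the pinned model.} Realize $G=B_1$. For each $y$, let $h_t(y)=(h_{t,e}(y))_e$ be the integrand of $\kappa U(y)$, and let $\zeta(y)=\log\E e^{\kappa U(y)}$. Multiply \eqref{eq:ito} by $2\nu(y)$, take expectations using \eqref{eq:ibp}, and sum over $y$. This gives
\[
2\,\E\langle\kappa U\rangle_\nu=2\,\E\langle\zeta\rangle_\nu+\E\int_0^1\sum_{e\cap S\ne\emptyset}\Bigl(2\sqrt{s_e}\,\Cov_\nu(\chi_{e\setminus S},h_{t,e})-\langle h_{t,e}^2\rangle_\nu\Bigr)dt .
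\]
For each Brownian path, $h_{t,e}$ is a function of $y$, so we may use it in the variational problem \eqref{eq:Phi} for $\nu$. For any $T'>0$, the summand is thus at most $s_e\Phi_{T'}(\nu,\chi_{e\setminus S})+T'\calE_\nu(h_{t,e})$.

\emph{Step 3: the test functions vary slowly.} Let $y\sim y'$. We have
\[
|U(y)-U(y')|\le8w_{\one}|f(\one,y)-f(\one,y')|,\qquad w_{\one}\,c_\nu(y,y')=c_\mu\bigl((\one,y),(\one,y')\bigr).
\]
Apply \eqref{eq:lip} with $\omega=c_\nu(y,y')$, and sum over the edges $y\sim y'$. We obtain
\[
\E\int_0^1\sum_e\calE_\nu(h_{t,e})\,dt\le C\,\E\,\calE_\mu(f).
\]

\emph{Step 4: the constant term.} By Step~1, $\zeta(y)\le\E[2^{-k}\sum_\sigma e^{\kappa U_\sigma(y)}]-1$. If every $f(\sigma,y)$ were replaced by $f(\one,y)$, this would be nonpositive by Lemma~\ref{lem:scalar}. Hence
\[
\zeta(y)\le C\,\E\sum_{\sigma\sim\sigma'}|f(\sigma,y)-f(\sigma',y)| .
\]
Let $\rho(y)=\exp\E\log\mu(\one,y)$, so that $\sum_y\rho(y)\le1$. By Gaussian concentration, a positive function $F$ with a $2\sqrt k$-Lipschitz logarithm satisfies $\E F^{\pm1}\le C\exp(\pm\E\log F)$. Gauge symmetry gives $\E w_{\one}=2^{-k}$, and so $\E\log w_{\one}\ge-C$. It follows that
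\[
\E\,\nu(y)\le C\rho(y),\qquad\E\bigl[1/\mu(\sigma,y)\bigr]\le C/\rho(y).
\]
Let $\calE_y$ be the part of $\calE_\mu(f)$ that comes from the edges $(\sigma,y)\sim(\sigma',y)$. Since $1/c_\mu(x,x')=1/\mu(x)+1/\mu(x')$, Cauchy--Schwarz gives $\zeta(y)\le C(\E\,\calE_y/\rho(y))^{1/2}$. Therefore
\[
\E\langle\zeta\rangle_\nu\le C\sum_y\bigl(\rho(y)\,\E\,\calE_y\bigr)^{1/2}\le C\bigl(\E\,\calE_\mu(f)\bigr)^{1/2}.
\]

\emph{Step 5: conclusion.} Write $E=\E\,\calE_\mu(f)$. Substituting Steps~2--4 into \eqref{eq:gauge} gives
\[
\E\,\Phi_T(\mu,\chi_S)\le D_k\sum_{e\cap S\ne\emptyset}s_e\,\E\,\Phi_{T'}(\nu,\chi_{e\setminus S})+(CT'-T)E+C\sqrt E .
\]
Take $T'=T/C_0$ with $C_0$ large. The last two terms are then at most $C\sqrt E-TE/2\le C^2/(2T)\le C_0/T$. \qed

\appendix

\section{Deferred proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:spectrum}}

Let $\rho_{\mathrm{sc}}$ be the semicircle law, and define $\gamma_j$ by $\rho_{\mathrm{sc}}([\gamma_j,2])=j/M$, so that $2-\gamma_j\asymp(j/M)^{2/3}$. We use two known facts, valid for each fixed $\epsilon>0$ and all large $M$.
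\begin{itemize}
\item \emph{Rigidity} \cite{EYY12}. With probability at least $1-1/M$, we have $|\lambda_j-\gamma_j|\le M^{-2/3+\epsilon}$ for all $j$.
\item \emph{The top gap} \cite[Lemma~3.4]{LS19}. For $M^{-1/3+\epsilon}\le t\le1$, we have $\Pr(\lambda_1-\lambda_2<tM^{-2/3})\le C_\epsilon tM^\epsilon$.
\end{itemize}
Take $\epsilon=10^{-4}$ and $t=M^{-0.001}$. With probability $1-M^{-c}$, we then have $\|W\|\le3$ and
\[
\sum_{j=2}^{J_0}\sigma_j^2\le J_0M^{-1/3+0.001}=o(M^{-0.33}).
\]
For $j>J_0$, we have $\lambda_1-\lambda_j=2-\gamma_j+O(M^{-2/3+\epsilon})$, and the error is $o(2-\gamma_j)$. This gives the bound on $\sigma_j^2$, and also
\[
\frac1M\sum_{j>J_0}\Bigl|\frac1{\lambda_1-\lambda_j}-\frac1{2-\gamma_j}\Bigr|\le CM^{-1/3+\epsilon}\sum_jj^{-4/3}=o(M^{-0.33}).
\]
Finally, by monotonicity of the summand, $\frac1M\sum_{j>J_0}(2-\gamma_j)^{-1}$ differs from $\int(2-\lambda)^{-1}d\rho_{\mathrm{sc}}(\lambda)=1$ by $O((J_0/M)^{1/3})=o(M^{-0.33})$. Since $1/\beta_M=1-q$, the lemma follows. \qed

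\subsection{Proof of Lemma~\ref{lem:scalar}}

Write $U_\sigma=w_\sigma[2(\chi(\sigma)-m)f-f^2]$. Then $\sum_\sigma U_\sigma=-f^2$ and $|U_\sigma|\le6w_\sigma|f|$. For $k\ge2$, the inequality $e^z\le1+z+z^2$ on $[-1,1]$ gives
\[
\sum_\sigma(e^{\kappa_kU_\sigma}-1)\le-\kappa_kf^2+36\kappa_k^2f^2=0 .
\]

For $k=1$, we have $w_\pm=(1\pm m)/2$, and the left side of the claim equals $e^{-f^2/2}\cosh z$ with $z=(1-m^2)f-mf^2/2$. Maximizing over $|m|$ gives $|z|\le|f|+|f|^3/16$. So it suffices to show that
\[
\operatorname{arccosh}(e^{f^2/2})\ge f+f^3/16\qquad\text{for }0\le f\le2 .
\]
Both sides vanish at $0$. Comparing the squares of their derivatives, with $t=f^2$, we need
\[
\frac t{1-e^{-t}}\ge\Bigl(1+\frac{3t}{16}\Bigr)^2\qquad\text{for }0<t\le4 .
\]
The left side equals $\frac t2+\frac t2\coth\frac t2\ge\max\{1+t/2,\,t\}$. The right side is at most $1+t/2$ when $t\le32/9$. It is at most $49/16<t$ when $32/9\le t\le4$. \qed

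\subsection{Proof of Lemma~\ref{lem:brownian}}

The Clark--Ocone formula states that $\omega(B_1)=\E\,\omega(B_1)+\int_0^1\E[\nabla\omega(B_1)\mid\mathcal F_t]\cdot dB_t$. So \eqref{eq:ibp} follows from It\^o's isometry.

The proof of \eqref{eq:lip} is a standard energy estimate for bounded martingales. Let $\widetilde{\mathbb P}$ be the law with density proportional to $\omega(B_1)$. By Girsanov's theorem, under $\widetilde{\mathbb P}$ the process $B$ has drift
\[
b_t=\frac{\E[\nabla\omega(B_1)\mid\mathcal F_t]}{\E[\omega(B_1)\mid\mathcal F_t]},\qquad|b_t|\le\Lambda .
\]
Let $X,X'$ be the martingales of $V,V'$. They take values in $[1/D,D]$, where $D=e^\Lambda$. Put $Y=X-X'$, and write $dY=\eta\cdot dB$ and $dX'=\xi\cdot dB$. Consider
\[
F=Y^2(A+X'^2),\qquad A=8D^2+2 .
\]
By It\^o's formula, the drift of $F$ under $\widetilde{\mathbb P}$ is
\[
(A+X'^2)|\eta|^2+4YX'\,\eta\cdot\xi+Y^2|\xi|^2+2Y(A+X'^2)\,\eta\cdot b+2Y^2X'\,\xi\cdot b .
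\]
Since $4D|Y||\eta||\xi|\le8D^2|\eta|^2+\frac12Y^2|\xi|^2$, the first three terms sum to at least $2|\eta|^2+\frac12Y^2|\xi|^2$. The last two sum to at least $-|\eta|^2-\frac14Y^2|\xi|^2-CY^2$. As $F\ge Y^2$, the bounded process $e^{Ct}F_t$ has drift at least $|\eta|^2+\frac14Y^2|\xi|^2$. By localization and monotone convergence,
\[
\widetilde\E\int_0^1\Bigl(|\eta|^2+\tfrac14Y^2|\xi|^2\Bigr)dt\le e^C\,\widetilde\E F_1\le C\,\widetilde\E\bigl(V(B_1)-V'(B_1)\bigr)^2 .
\]
Since $h-h'=\eta/X-Y\xi/(XX')$, this proves \eqref{eq:lip}. \qed

\end{document}
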